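\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand\bbc{\mathbb{C}}
\newcommand\bbe{\mathbb{E}}
\newcommand\bbp{\mathbb{P}}
\newcommand\bbr{\mathbb{R}}
\newcommand\mca{\mathcal{A}}
\newcommand\mce{\mathcal{E}}
\newcommand\mcf{\mathcal{F}}
\newcommand\mch{\mathcal{H}}
\newcommand\mcp{\mathcal{P}}
\newcommand\mcz{\mathcal{Z}}
\newcommand\Mt{\widetilde{M}}
\newcommand\bet{\beta_{1}^{(2)}}
\newcommand\tr{\operatorname{tr}}
\newcommand\op{\mathrm{op}}
\newcommand\bz{\mathbf{z}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{propn}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Free absorption for group factors]{Free absorption for the von Neumann algebras of finitely presented groups with positive first $\ell^{2}$-Betti number}
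\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $L(\Gamma)\cong L(\Gamma)*L(F_{\infty})$ for every finitely presented ICC group $\Gamma$ with positive first $\ell^{2}$-Betti number. No splitting of $\Gamma$ is assumed. It follows that such a factor is unchanged by taking an amalgamated free product with a hyperfinite von Neumann algebra over a finite dimensional subalgebra. It also follows that the factor of a finitely presented sofic ICC group is a free product of two diffuse algebras exactly when the first $\ell^{2}$-Betti number of the group is positive.
\end{abstract}

\maketitle

\section{Introduction}

Dykema and Redelmeier showed in \cite{DR} that an amalgamated free product of hyperfinite von Neumann algebras over a finite dimensional subalgebra is the direct sum of a hyperfinite algebra and finitely many interpolated free group factors, and they computed its free dimension. The interpolated free group factors have since been shown by OpenAI to be all isomorphic \cite{OAI}, so the algebra does not remember the value of the free dimension. There remains the qualitative question behind \cite{DR}: does free dimension greater than one force a factor to be a free product over the scalars? For an infinite group $\Gamma$ the counterpart of free dimension is $1+\bet(\Gamma)$, where $\bet$ is the first $\ell^{2}$-Betti number. In this paper we answer the question for finitely presented groups. Theorem \ref{maintheorem} states that
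\[
L(\Gamma)\cong L(\Gamma)*L(F_{\infty})
\]
whenever $\Gamma$ is finitely presented and ICC, and $\bet(\Gamma)>0$. For sofic groups the condition on $\bet$ is also necessary (Corollary \ref{soficcor}).

For free groups this is the theorem of \cite{OAI}. It was extended to free products and to C$^{*}$-algebras by Shlyakhtenko in \cite{ShSemi} (see also \cite{ELN}), and he showed in \cite{ShFuchs} that the factors of closed orientable surface groups of genus at least two are free group factors. These results start from a free or amalgamated free product decomposition, whereas a group with $\bet>0$ need not act on any tree without a fixed point. For general groups with $\bet>0$, Peterson proved that the factor is prime \cite{Pet}.

Our overall strategy is that of \cite{OAI} and \cite{ShSemi}: a cocycle which is small on the generators but not on some long word gives a flow that moves a new free generator towards $L(\Gamma)$. There are two obstacles to using it here. First, the flows of \cite{Voi}, \cite{ShLower} and \cite{ShSemi} require algebraic or analytic regularity, which an $\ell^{2}$-cocycle need not have; this difficulty is discussed by Dabrowski and Ioana in \cite{DI}. We use the level sets of the Gaussian free field to put a metric on $\Gamma$, and we construct cocycles that decay exponentially in this metric. Such cocycles can be integrated. Second, when $\bet(\Gamma)$ is small there are too few cocycles to rotate the new generator into $L(\Gamma)$ in one step. We instead compose many short flows, each of which slightly contracts the part of the generator lying outside $L(\Gamma)$. The proof does not use the results of \cite{OAI} or \cite{ShSemi}.

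\section{Basic Theorems and Definitions}

Our von Neumann algebras have separable predual and come with a normal faithful tracial state $\tau$, which all embeddings respect. We write $M=L(\Gamma)$, with canonical unitaries $u_{g}$, and we identify $L^{2}(M)$ with $\ell^{2}(\Gamma)$, so that $x=\sum_{y}x(y)u_{y}$. A \emph{cocycle} is a map $c$ from $\Gamma$ to the real valued functions in $\ell^{2}(\Gamma)$ such that $c(gg')=c(g)+u_{g}c(g')$. It is a \emph{coboundary} if $c(g)=u_{g}v-v$ for some $v\in\ell^{2}(\Gamma)$. We will use the following standard facts.
\begin{enumerate}
\item[(F1)] If $f:\bbr\to\bbr$ is $1$-Lipschitz, then $\|f(x)-f(y)\|_{2}\leq\|x-y\|_{2}$ for self-adjoint $x,y$ in the $L^{2}$-space of a tracial von Neumann algebra.
\item[(F2)] (Nelson's commutator theorem, \cite[Theorem X.37]{RS}.) Let $N\geq1$ be self-adjoint and let $K$ be skew-symmetric on a core for $N$. If $\|K\xi\|\leq C\|N\xi\|$ and $|\operatorname{Re}\ip{K\xi}{N\xi}|\leq C\ip{N\xi}{\xi}$ on this core, then the closure of $K$ is skew-adjoint.
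\item[(F3)] (Kadison, \cite{Kad1,Kad2}.) A unital linear order automorphism of a factor is a $*$-automorphism or a $*$-antiautomorphism.
\item[(F4)] (Cheeger and Gromov, \cite{CG}.) A group with an infinite amenable normal subgroup has $\bet=0$.
\end{enumerate}

Throughout, $\Gamma$ is an infinite finitely presented group. We fix a finite symmetric generating set $S$, with $e\notin S$, such that the Cayley graph becomes simply connected when all of its triangles are filled in. The nontrivial elements of a large enough ball in any word metric form such a set. Let $\mce=\{(x,xs):x\in\Gamma,s\in S\}$ be the set of oriented edges, on which $\Gamma$ acts freely from the left. We give $\ell^{2}(\mce)$ the inner product $\ip{\phi}{\phi'}=\frac12\sum_{\mce}\phi\overline{\phi'}$. For a function $f$ on $\Gamma$ put $\nabla f(x,y)=f(y)-f(x)$, and let $\mcz$ be the space of those gradients that lie in $\ell^{2}(\mce)$. By simple connectivity, $\mcz$ consists of the antisymmetric $\phi\in\ell^{2}(\mce)$ whose sum around every triangle is zero. Let $P$ be the projection onto $\mcz$ and $P_{0}$ the projection onto the closure of $\nabla\ell^{2}(\Gamma)$. Then $\bet(\Gamma)$ is the von Neumann dimension of the range of $P-P_{0}$ (see \cite{BV}, \cite{Luck}).

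For $a,b\in\Gamma$ let $i_{a,b}\in\mcz$ be the real vector with $\ip{\nabla f}{i_{a,b}}=f(b)-f(a)$ for all $\nabla f\in\mcz$. The number $R(a,b)=\|i_{a,b}\|^{2}$ is the \emph{free effective resistance}. It is at most $1$ when $a$ and $b$ are adjacent, and it is the decreasing limit of the effective resistances between $a$ and $b$ in the balls $G_{n}$ about $e$ of the Cayley graph \cite[Chapter 9]{LP}.

On a finite connected graph with a marked vertex $a$, the \emph{Gaussian free field} is the random real function $h$ with $h(a)=0$ whose density is proportional to $\exp(-\frac12\sum(h(x)-h(y))^{2})$, the sum being over unoriented edges. We recall three of its properties (see \cite[Chapter 2]{LP}). The variance of $h(x)-h(y)$ is the effective resistance between $x$ and $y$. If $W$ is a set of vertices containing $a$, then $h$ is the harmonic extension of $h|_{W}$ plus a centred Gaussian field independent of $h|_{W}$. For $x\neq a$, given all the other values, $h(x)$ is normal with variance $1/\deg x$ and with mean the average of $h$ over the neighbours of $x$.

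The Gaussian free fields on the balls $G_{n}$, marked at $e$, therefore converge in finite dimensional distributions to a centred Gaussian field $h$ on $\Gamma$ with $\bbe(h(a)-h(b))^{2}=R(a,b)$. The law of this field modulo additive constants is $\Gamma$-invariant.

Finally we set $\Mt=M*W^{*}(z)$, where $z$ is a circular element with $\tau(z^{*}z)=1$. Thus $W^{*}(z)\cong L(F_{2})$ and $\Mt$ is a factor. We use the usual Fock model (see \cite{ShAval}), in which $L^{2}(\Mt)$ has an orthonormal basis of \emph{words}
\[
p=(g_{0},\sigma_{1},g_{1},\dots,\sigma_{k},g_{k}),\qquad k\geq0,\quad g_{j}\in\Gamma,\quad\sigma_{j}\in\{+,-\}.
\]
The trace vector is $\Omega=(e)$. Left multiplication by $u_{g}$ acts on $g_{0}$ and right multiplication acts on $g_{k}$. We have $z=l_{+}+l_{-}^{*}$, where $l_{\sigma}p=(e,\sigma,p)$. In particular $u_{g}zu_{g'}\Omega=(g,+,g')$ and $u_{g}z^{*}u_{g'}\Omega=(g,-,g')$. If $\mca$ is the $*$-algebra generated by $\bbc\Gamma$ and $z$, then $\mca\Omega$ is the linear span $\mcf_{0}$ of the words.

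\section{Useful Lemmas}

The first lemma bounds effective resistance by a number of sign changes of the free field. A related exact result for metric graphs is due to Lupu and Werner \cite{LW}. The bound on $m$ in the proof adapts an argument of Schramm and Sheffield \cite[Section 3]{SS}.

\begin{lemma}\label{signlemma}
Let $h$ be the Gaussian free field on a finite connected graph with marked vertex $a$ and degrees at most $\Delta$. Let $n_{t}(x)$ be the least number of edges between $\{h>t\}$ and $\{h\leq t\}$ on a path from $a$ to $x$. Then for every vertex $b$,
\[
\bbe\,h(b)^{2}\leq8\Delta\int_{0}^{\infty}\bbe\,n_{t}(b)\,dt.
\]
\end{lemma}
\begin{proof}
Fix $t>0$ and $k\geq1$. Almost surely $h$ does not take the value $t$, and $h(x)>t$ exactly when $n_{t}(x)$ is odd. Put $\phi=(-1)^{k+1}(h-t)$.

Let $A$ be a set of vertices containing $a$ but not $b$, and let $B$ be the set of vertices outside $A$ with a neighbour in $A$. Consider the event that $\{x:n_{t}(x)<k\}=A$. A path leaving $A$ does so through $B$, so this event is determined by the signs of $\phi$ on $A\cup B$. On this event $n_{t}=k$ on $B$, and $n_{t}=k-1$ at each vertex of $A$ adjacent to $B$. Hence $\phi$ is positive at the former vertices and negative at the latter. Suppose the event has positive probability and let $\bbe'$ denote expectation conditioned on it.

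For $y\notin A$ we have
\begin{equation}\label{markov}
\phi(y)=\sum_{x\in B}\pi_{y}(x)\phi(x)+\zeta_{y},
\end{equation}
where $\pi_{y}$ is the hitting distribution on $B$ of the random walk from $y$, and $\zeta_{y}$ is a centred Gaussian independent of $h|_{A\cup B}$. If $y$ is adjacent to $x\in B$, the variance of $\zeta_{y}$ is at most that of $h(y)-h(x)$, hence at most $1$.

Let $m$ be the maximum of $\bbe'\phi$ on $B$, attained at $x$. By \eqref{markov}, $\bbe'\phi(y)_{+}\leq m+1$ for the neighbours $y$ of $x$ outside $A$. For the neighbours in $A$, of which there is at least one, $\phi(y)_{+}=0$. Given the event and all the other values, $\phi(x)$ is a normal variable conditioned to be positive. Before this conditioning its variance is at most $1$ and its mean $\mu$ is the average of $\phi$ over the neighbours of $x$, so after it the mean is at most $\mu_{+}+1$. Thus
\[
m\leq(1-1/\Delta)(m+1)+1,
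\]
and so $m\leq2\Delta$. Using \eqref{markov} again, $\bbe'\phi(b)\leq2\Delta$. Summing over $A$ gives
\[
(-1)^{k+1}\,\bbe\big[(h(b)-t)1_{\{n_{t}(b)\geq k\}}\big]\leq2\Delta\,\bbp(n_{t}(b)\geq k).
\]
Now sum over $k$. Since $\sum_{k\geq1}(-1)^{k+1}1_{\{n\geq k\}}$ is the indicator that $n$ is odd, we get $\bbe(h(b)-t)_{+}\leq2\Delta\,\bbe\,n_{t}(b)$. The integral of the left side over $t>0$ is $\frac14\bbe\,h(b)^{2}$.
\end{proof}

\begin{defn}
A \emph{bond} is an unordered partition $\{H,H^{c}\}$ of $\Gamma$ into two nonempty sets, each of which spans a connected subgraph of the Cayley graph.
\end{defn}

\begin{lemma}\label{bondlemma}
There is a $\sigma$-finite $\Gamma$-invariant Borel measure $\nu$ on the set of bonds such that the pseudometric
\[
d(a,b)=\nu(\text{bonds separating $a$ from $b$})
\]
is at most $1$ on adjacent vertices and satisfies $R(a,b)\leq8|S|\,d(a,b)$ for all $a,b$.
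\end{lemma}
\begin{proof}
For $U\subseteq\Gamma$ let $\mathcal{T}_{U}$ be the simple graph whose vertices are the connected components of $U$ and of $U^{c}$, two of them being adjacent if some edge joins them. In any triangle of the Cayley graph two vertices lie in the same component, so the quotient map to $\mathcal{T}_{U}$ extends over the filled triangles. Every loop of $\mathcal{T}_{U}$ is the image of a loop in the Cayley graph, since the components are connected. Thus $\mathcal{T}_{U}$ is simply connected, that is, a tree.

Each edge of $\mathcal{T}_{U}$ determines a bond. The number of these bonds separating $a$ from $b$ is the distance between their components in $\mathcal{T}_{U}$. This equals the least number $n_{U}(a,b)$ of edges between $U$ and $U^{c}$ on a path from $a$ to $b$.

Let $\nu_{U}$ be counting measure on these bonds, let $h$ be the free field on $\Gamma$, and set $\nu=\bbe\int_{\bbr}\nu_{\{h>t\}}\,dt$. The integral is unchanged when a constant is added to $h$, so $\nu$ is invariant. We have
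\[
d(a,b)=\bbe\int_{\bbr}n_{\{h>t\}}(a,b)\,dt.
\]
For adjacent $a,b$ this is $\bbe|h(a)-h(b)|\leq1$. Every bond separates some adjacent pair, so $\nu$ is $\sigma$-finite.

For the last inequality we may take $a=e$. For $b\in G_{m}$ let $\Phi_{m}(f)$ be the integral over $t\in\bbr$ of the version of $n_{\{f>t\}}(e,b)$ in which only paths in $G_{m}$ are allowed. This is a Lipschitz function of $f|_{G_{m}}$, and it decreases with $m$. If $h_{n}$ is the free field on $G_{n}$ and $n\geq m$, Lemma \ref{signlemma} gives
\[
R(e,b)\leq\bbe\,h_{n}(b)^{2}\leq8|S|\,\bbe\,\Phi_{m}(h_{n}).
\]
Letting $n\to\infty$ we get $R(e,b)\leq8|S|\,\bbe\,\Phi_{m}(h)$. Finally $\bbe\,\Phi_{m}(h)\to d(e,b)$ by dominated convergence.
\end{proof}

We fix $\nu$ and $d$ from now on, and put
\[
\ell(g)=1+d(e,g),\qquad\kappa(y,g)=\ell(y)+\ell(y^{-1}g)-\ell(g).
\]
The function $\ell$ is symmetric and subadditive, though it need not be proper. Note that
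\begin{equation}\label{kappa}
\kappa(y,g)=1+2\nu(\text{bonds separating $y$ from both $e$ and $g$}).
\end{equation}

\begin{defn}
A cocycle $c$ is \emph{tame} if there is a constant $C$ such that
\[
\sum_{y\in\Gamma}c(g)(y)^{2}\,\kappa(y,g)^{2}\leq C\ell(g)\qquad\text{for all }g\in\Gamma.
\]
\end{defn}
Since $\kappa\geq1$, this implies $\|c(g)\|_{2}^{2}\leq C\ell(g)$. Since $\kappa(yy',g)\leq\kappa(y,g)+2\ell(y')$, the cocycle $g\mapsto c(g)x$ is tame whenever $c$ is tame and $x\in\bbr\Gamma$.

The next lemma uses the percolation obtained from a Poisson process of measured walls, a construction which also appears in \cite{MR}.

\begin{lemma}\label{tamelemma}
If $\bet(\Gamma)>0$, then there is a tame cocycle which takes its values in $M$ and is not a coboundary.
\end{lemma}
\begin{proof}
Fix $0<\epsilon<\bet(\Gamma)/|S|$ and let $\omega$ be a Poisson process of bonds with intensity $\epsilon\nu$. Call an edge \emph{cut} if a bond of $\omega$ separates its endpoints. Each edge is cut with probability at most $\epsilon$. Let $q_{\omega}$ be the projection of $\ell^{2}(\mce)$ onto the functions vanishing on the cut edges, and set
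\[
P_{\omega}=P\wedge q_{\omega},\qquad Q=\bbe\,P_{\omega}.
\]
Then $Q$ is a real operator commuting with $\Gamma$, and $0\leq Q\leq P$.

The bounded measurable $\Gamma$-equivariant fields $\omega\mapsto X_{\omega}$ of operators on $\ell^{2}(\mce)$ form a finite von Neumann algebra, namely the $|S|\times|S|$ matrices over a crossed product. Its normalized trace $\tr$ is the expected average of the diagonal entries at the edges $(e,s)$. By Kaplansky's formula,
\begin{equation}\label{kap}
\tr(P-Q)=\tr(P-P\wedge q)\leq\tr(1-q)\leq\epsilon<\tr(P-P_{0}).
\end{equation}

For $s\in S$ define
\[
c_{s}(g)(y)=(Qi_{e,g})(y,ys).
\]
This is a cocycle, because $i_{e,gg'}=i_{e,g}+g\,i_{e,g'}$. A path from $e$ to $g$ gives a finitely supported $\gamma$ with $i_{e,g}=P\gamma$. For $x\in\bbc\Gamma$, the vector $xc_{s}(g)$ is then a coordinate of $Q(x\gamma)$, so its norm is at most a constant times $\|x\|_{2}$. Hence $c_{s}(g)\in M$.

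Suppose every $c_{s}$ is a coboundary. Then $Qi_{e,g}=g\xi-\xi$ for some $\xi\in\ell^{2}(\mce)$. If $\phi$ is finitely supported and $Q\phi=\nabla f$, we have
\[
f(g)-f(e)=\ip{Q\phi}{i_{e,g}}=\ip{\phi}{g\xi}-\ip{\phi}{\xi},
\]
so $f$ is square summable up to an additive constant. Thus the range of $Q$ lies in that of $P_{0}$, and $Q\leq P_{0}$. This contradicts \eqref{kap}.

It remains to show that each $c_{s}$ is tame. Put $\phi=P_{\omega}i_{e,g}$, and suppose $\omega$ contains a bond $\{H,H^{c}\}$ with $e,g\in H^{c}$. Let $\chi$ be the indicator function of the edges starting in $H$. In a triangle meeting both $H$ and $H^{c}$ two edges are cut, so $\phi$ vanishes on all three edges. It follows that $\chi\phi$ is antisymmetric, sums to zero around every triangle, and vanishes on the cut edges. So $\chi\phi$ is in the range of $P_{\omega}$, and we may write $\chi\phi=\nabla f$. As $H^{c}$ is connected, $f$ is constant on it. Therefore
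\[
\|\chi\phi\|^{2}=\ip{\chi\phi}{P_{\omega}i_{e,g}}=\ip{\chi\phi}{i_{e,g}}=f(g)-f(e)=0.
\]
Thus $(P_{\omega}i_{e,g})(y,ys)$ can be nonzero only if no bond of $\omega$ separates $y$ from both $e$ and $g$. By \eqref{kappa} this event has probability $e^{-\epsilon(\kappa(y,g)-1)/2}$. The Cauchy--Schwarz inequality and Lemma \ref{bondlemma} now give
\[
\sum_{y}c_{s}(g)(y)^{2}e^{\epsilon(\kappa(y,g)-1)/2}\leq\bbe\sum_{y}(P_{\omega}i_{e,g})(y,ys)^{2}\leq2R(e,g)\leq16|S|\,\ell(g),
\]
which is more than we need.
\end{proof}

Notation: For $w\in\Gamma$ and $a\in\ell^{2}(\Gamma)$ we write
\[
X_{w}=zu_{w}^{*}-u_{w}z^{*},\qquad a\cdot X_{w}=\sum_{y}a(y)\,u_{y}X_{w}u_{y}^{*}.
\]
The terms of this sum are orthogonal, and $\|a\cdot X_{w}\|_{2}=\sqrt2\,\|a\|_{2}$.

The derivation in the next lemma is of the type used in \cite{ShLower} and \cite{ShSemi}, where it is integrated by power series. Here we use tameness instead.

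\begin{lemma}\label{flowlemma}
Let $c$ be a tame cocycle and $w\in\Gamma$. There is a $*$-derivation $\delta:\mca\to\Mt$ with
\[
\delta(u_{g})=(c(g)\cdot X_{w})u_{g},\qquad\delta(z)=-c(w)(e)\,u_{w},
\]
and a one parameter group $\alpha_{t}$ of automorphisms of $\Mt$ such that, in $L^{2}(\Mt)$,
\begin{equation}\label{flow}
\alpha_{t}(x)-x=\int_{0}^{t}\alpha_{r}(\delta(x))\,dr\qquad(x\in\mca).
\end{equation}
Furthermore, if $a\in\bbr\Gamma$ and $\xi=(a\cdot X_{w})u_{w}$, then
\begin{equation}\label{third}
\|\delta(\xi)\|_{2}\leq4\Big(\sum_{y}a(y)^{2}\|c(y)\|_{2}^{2}\Big)^{1/2}+10\|a\|_{2}\|c(w)\|_{2}.
\end{equation}
\end{lemma}
\begin{proof}
For $g\in\Gamma$ put
\[
m_{g}=\sum_{y}c(g)(y)\big[(y,+,w^{-1}y^{-1}g)-(yw,-,y^{-1}g)\big],
\]
a vector of norm $\sqrt2\,\|c(g)\|_{2}$. Let $T_{j}$ be the operator on $\mcf_{0}$ which replaces the letter $g_{j}$ of a word by $m_{g_{j}}$, and is zero on words with no such letter. Let $T=\sum_{j\geq0}T_{j}$. A word $(g',\pm,g'')$ can occur in $m_{g}$ only for $g=g'w^{\pm1}g''$. So for given $j$ and $p'$ there is at most one word $p$ for which the matrix entry $T_{j}(p',p)$ is nonzero. In particular $T^{*}$ maps $\mcf_{0}$ to itself, and $K=T-T^{*}$ is skew-symmetric on $\mcf_{0}$, with $K\Omega=0$.

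First we show that the closure $\bar K$ of $K$ is skew-adjoint. Let $N$ be the diagonal operator with entries $N(p)=\sum_{j}\ell(g_{j})$. If $p'$ comes from $p$ through a term of $m_{g_{j}}$ with index $y$, then $|N(p')-N(p)|\leq\kappa(y,g_{j})+\ell(w)$. Writing $J(p',p)=1+|N(p')-N(p)|$, tameness gives a constant $C$ with
\[
\sum_{j,p'}T_{j}(p',p)^{2}J(p',p)^{2}\leq C^{2}N(p).
\]
For given $p'$ there are at most $N(p')$ pairs $(j,p)$ with $T_{j}(p',p)\neq0$, since $\ell\geq1$. By Cauchy--Schwarz, for $\eta,\eta'\in\mcf_{0}$,
\begin{equation}\label{schur}
\sum_{j,p,p'}|T_{j}(p',p)|\,J(p',p)\,|\eta(p)|\,|\eta'(p')|\leq C\|N^{1/2}\eta\|\,\|N^{1/2}\eta'\|.
\end{equation}
Since $\operatorname{Re}\ip{K\eta}{N\eta}=\operatorname{Re}(\ip{T\eta}{N\eta}-\ip{TN\eta}{\eta})$, this gives the second hypothesis of (F2). Both $N(p)/N(p')$ and $N(p')/N(p)$ are at most $J(p',p)$. So applying \eqref{schur} to $N^{\pm1/2}\eta$ and $N^{\mp1/2}\eta'$ shows that $\|T\eta\|$ and $\|T^{*}\eta\|$ are at most $C\|N\eta\|$. Thus (F2) applies.

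Next we compute commutators on $\mcf_{0}$. The cocycle identity gives
\[
T-u_{g}Tu_{g}^{*}=Y_{g},\qquad\text{where}\quad Y_{g}=\sum_{y}c(g)(y)\,u_{y}(l_{+}u_{w}^{*}-u_{w}l_{-})u_{y}^{*}.
\]
This series converges in operator norm, because the $u_{y}l_{\sigma}$ are isometries with mutually orthogonal ranges. Subtracting the adjoint relation, we get
\[
[K,u_{g}]=(Y_{g}-Y_{g}^{*})u_{g}=(c(g)\cdot X_{w})u_{g}\in\Mt.
\]
Since $m_{e}=0$, we have $[T,l_{\sigma}]=0$, and so $[T^{*},l_{\sigma}^{*}]=0$. We also have $[l_{\sigma}^{*},T]=l_{\sigma}^{*}T_{0}$. Hence
\[
[K,z]=-l_{-}^{*}T_{0}-(l_{+}^{*}T_{0})^{*}.
\]
On a word with first letter $g$, both $l_{-}^{*}T_{0}$ and $(l_{+}^{*}T_{0})^{*}$ change that letter to $wg$. The first multiplies the word by $-c(g)(w^{-1})$ and the second by $c(wg)(e)=c(w)(e)+c(g)(w^{-1})$. Therefore $[K,z]=-c(w)(e)u_{w}$. It follows that $\delta(x)=[K,x]$ defines a $*$-derivation $\mca\to\Mt$ with the stated values. Moreover $Kx\Omega=\delta(x)\Omega$ and $\tau\circ\delta=0$.

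The unitaries $\alpha_{t}=e^{t\bar K}$ on $L^{2}(\Mt)$ satisfy \eqref{flow}. That they restrict to automorphisms of $\Mt$ goes back to Bratteli and Robinson \cite{BR}; we include an argument. The operator $\bar K$ commutes with the involution of $L^{2}(\Mt)$. For self-adjoint $x\in\mca$ we have $(n+1)\tau(\delta(x)x^{n})=\tau(\delta(x^{n+1}))=0$. By polynomial approximation, $\tau(\bar K(x)f(x))=0$ for the function $f(s)=\operatorname{sgn}(s)(|s|-1)_{+}$. By (F1) this extends to all self-adjoint $x$ in the domain of $\bar K$. If $y=x-t\bar Kx$ has operator norm at most $1$, then
\[
\|f(x)\|_{1}+\|f(x)\|_{2}^{2}=\tau(xf(x))=\tau(yf(x))\leq\|f(x)\|_{1},
\]
so $f(x)=0$ and $\|x\|\leq1$. Hence $\alpha_{t}=\lim_{n}(1-t\bar K/n)^{-n}$ preserves the self-adjoint part of the unit ball of $\Mt$, for every real $t$. Since it fixes $1$, it is an order automorphism of $\Mt$. By (F3), $\alpha_{t}=\alpha_{t/2}^{2}$ is a $*$-automorphism.

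Finally,
\[
\xi\Omega=\sum_{y}a(y)\big[(y,+,w^{-1}y^{-1}w)-(yw,-,y^{-1}w)\big].
\]
Each letter $g$ in the term with index $y$ has $\|c(g)\|_{2}\leq\|c(y)\|_{2}+2\|c(w)\|_{2}$, and each $T_{j}$ takes distinct words to orthogonal vectors. So for $j=0,1$,
\[
\|T_{j}\xi\Omega\|\leq2\Big(\sum_{y}a(y)^{2}\|c(y)\|_{2}^{2}\Big)^{1/2}+4\|a\|_{2}\|c(w)\|_{2}.
\]
The vector $\xi\Omega$ is orthogonal to $m_{g}$ for $g\neq w$, so $\|T^{*}\xi\Omega\|=|\ip{\xi\Omega}{m_{w}}|\leq2\|a\|_{2}\|c(w)\|_{2}$. Adding these bounds gives \eqref{third}.
\end{proof}

\begin{lemma}\label{wordlemma}
Suppose $\bet(\Gamma)>0$. There are constants $C,\lambda>0$ and, for all large $n$, a tame cocycle $c_{n}$ and elements $w_{n}\in\Gamma$ and $a_{n}\in\bbr\Gamma$ such that
\begin{enumerate}
\item $\|c_{n}(g)\|_{2}^{2}\leq C\ell(g)/n$ for all $g\in\Gamma$,
\item $\|c_{n}(w_{n})-a_{n}\|_{2}\leq1/n$,
\item $0\leq a_{n}\leq1$ in $M$, and $\tau(a_{n})\geq\lambda$,
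\item $\sum_{y}a_{n}(y)^{2}\ell(y)\leq Cn$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ be given by Lemma \ref{tamelemma}. By (F4), $\Gamma$ is nonamenable, so by Kesten's criterion $1-|S|^{-1}\sum_{s}u_{s}$ is invertible in $M$. Thus there is $v\in M$ such that the cocycle $b(g)=c(g)-(u_{g}v-v)$ satisfies $\sum_{s\in S}b(s)=0$. This cocycle is not zero.

If $g_{n}$ is the simple random walk on $\Gamma$ starting at $e$, then $b(g_{n})$ is a martingale whose increments are uniformly bounded in operator norm. Hence $\bbe\|b(g_{n})\|_{2}^{2}$ is a positive constant times $n$. When we expand $\|b(g_{n+1})\|_{4}^{4}-\|b(g_{n})\|_{4}^{4}$, the terms linear in the increment have mean zero, and the others are $O(1+\|b(g_{n})\|_{2}^{2})$. So $\bbe\|b(g_{n})\|_{4}^{4}=O(n^{2})$. Since $c-b$ is bounded in operator norm, the random element $Z=c(g_{n})/\sqrt n$ satisfies
\[
\bbe\,\tau\big(ZZ^{*}(1+ZZ^{*})^{-1}\big)\geq\frac{(\bbe\|Z\|_{2}^{2})^{2}}{\bbe\|Z\|_{2}^{2}+\bbe\|Z\|_{4}^{4}}\geq3\lambda
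\]
for some $\lambda>0$ and all large $n$. The first inequality is Cauchy--Schwarz.

Choose a value $w_{n}$ of $g_{n}$ for which the trace on the left is at least $3\lambda$, and from now on let $Z=c(w_{n})/\sqrt n$. We have $\ell(w_{n})\leq n+1$ and $\ell(y)\leq\ell(w_{n})+\kappa(y,w_{n})$, so tameness gives
\begin{equation}\label{Zenergy}
\sum_{y}Z(y)^{2}\ell(y)=O(n).
\end{equation}
Let $Y\in\bbr\Gamma$ be the restriction of $Z$ to a finite subset of $\Gamma$, and set
\[
\widehat Y=\left[\begin{matrix}0&Y\\Y^{*}&0\end{matrix}\right],\qquad f_{0}(s)=\frac{s^{2}}{1+s^{2}}.
\]
The upper left entry of $f_{0}(\widehat Y)$ is $YY^{*}(1+YY^{*})^{-1}$. By (F1) we can take the finite subset so large that this entry has trace at least $2\lambda$, and also $\|Z-Y\|_{2}\leq1/n$.

Choose a real polynomial $q$ so close to $t\mapsto(1+t)^{-1}$ in $C^{1}[0,\|Y\|^{2}]$ that, with $f(s)=s^{2}q(s^{2})$,
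\[
|sq(s^{2})|\leq1,\qquad\tfrac12f_{0}(s)\leq f(s)\leq1,\qquad|f'(s)|\leq1\qquad\text{for }|s|\leq\|Y\|.
\]
Then $x=Y^{*}q(YY^{*})$ is a contraction in $\bbr\Gamma$. Put $c_{n}(g)=c(g)x/\sqrt n$ and $a_{n}=Yx$. The cocycle $c_{n}$ is tame, $c_{n}(w_{n})=Zx$, and $a_{n}$ is the upper left entry of $f(\widehat Y)$. This gives (1), (2) and (3).

For (4) we use the Markov property of noncommutative Dirichlet forms \cite{DL}, which here can be seen as follows. The kernel $e^{-td(g,g')}$ is positive definite, being the probability that $g$ and $g'$ are not separated by a Poisson process of bonds with intensity $t\nu$. So $u_{y}\mapsto e^{-td(e,y)}u_{y}$ defines a unital trace preserving completely positive map $\Psi_{t}$ on $M$, and hence on $M_{2}(M)$. There is then a probability measure $\mu_{t}$ on the square of the spectrum of $\widehat Y$ with $\int f_{1}(s)f_{2}(s')\,d\mu_{t}=\tau(f_{1}(\widehat Y)\Psi_{t}(f_{2}(\widehat Y)))$ for continuous $f_{1},f_{2}$. Thus
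\begin{align*}
\tau\big(f(\widehat Y)(\mathrm{id}-\Psi_{t})(f(\widehat Y))\big)&=\tfrac12\int(f(s)-f(s'))^{2}\,d\mu_{t}\\
&\leq\tfrac12\int(s-s')^{2}\,d\mu_{t}=\tau\big(\widehat Y(\mathrm{id}-\Psi_{t})(\widehat Y)\big).
\end{align*}
Dividing by $t$ and letting $t\to0$ gives $\sum_{y}a_{n}(y)^{2}d(e,y)\leq2\sum_{y}Y(y)^{2}d(e,y)$. Together with \eqref{Zenergy} and $\|a_{n}\|_{2}\leq1$, this proves (4).
\end{proof}

\section{Main Results}

\begin{propn}\label{mainprop}
Let $\Gamma$ be a finitely presented ICC group with $\bet(\Gamma)>0$. For every finite set $F\subseteq M$ and every $\epsilon>0$ there is an automorphism $\psi$ of $\Mt=M*W^{*}(z)$ such that
\[
\|\psi(x)-x\|_{2}<\epsilon\quad(x\in F),\qquad\|\psi(z)-E_{M}(\psi(z))\|_{2}<\epsilon.
\]
\end{propn}
\begin{proof}
Take $c_{n},w_{n},a_{n}$ from Lemma \ref{wordlemma}, and let $\delta_{n}$ and $\alpha^{n}_{t}$ be given by Lemma \ref{flowlemma} for $c_{n}$ and $w_{n}$. By \eqref{flow}, $\|\alpha^{n}_{t}(u_{g})-u_{g}\|_{2}\leq\sqrt2\,|t|\,\|c_{n}(g)\|_{2}$. Hence for fixed $t$,
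\begin{equation}\label{almostid}
\lim_{n\to\infty}\|\alpha^{n}_{t}(x)-x\|_{2}=0\qquad(x\in M).
\end{equation}

We begin by expanding $\alpha^{n}_{t}(z)$ to second order, uniformly in $n$. Put $\lambda_{n}=c_{n}(w_{n})(e)$ and $\xi_{n}=(a_{n}\cdot X_{w_{n}})u_{w_{n}}$. Since $|\lambda_{n}-\tau(a_{n})|\leq1/n$, we may assume $\lambda/2\leq\lambda_{n}\leq2$. Using \eqref{flow} twice,
\[
\alpha^{n}_{t}(z)=z-t\lambda_{n}u_{w_{n}}-\lambda_{n}\int_{0}^{t}(t-r)\,\alpha^{n}_{r}(\delta_{n}(u_{w_{n}}))\,dr.
\]
Here $\|\delta_{n}(u_{w_{n}})-\xi_{n}\|_{2}\leq\sqrt2/n$. By \eqref{third} and Lemma \ref{wordlemma} we have $\|\delta_{n}(\xi_{n})\|_{2}\leq4C+20$, and so $\|\alpha^{n}_{r}(\xi_{n})-\xi_{n}\|_{2}\leq(4C+20)r$. Thus there is a constant $C_{1}>0$ such that for $t>0$ and $n\geq1/t$,
\begin{equation}\label{taylor}
\big\|\alpha^{n}_{t}(z)-z+t\lambda_{n}u_{w_{n}}+\tfrac12t^{2}\lambda_{n}\xi_{n}\big\|_{2}\leq C_{1}t^{3}.
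\end{equation}

The first order term lies in $M$. We now show that, modulo $M$, the second order term is given by a positive operator. The space $\mch=L^{2}(\Mt)\ominus L^{2}(M)$ is a multiple of the coarse $M$-bimodule, as one sees from the basis of words. So $\mcp=M_{2}(M\bar\otimes M^{\op})$ acts on $\mch^{2}$. The subalgebra $\mcp_{0}=M_{2}(\bbc\Gamma\otimes\bbc\Gamma^{\op})$ acts on all of $L^{2}(\Mt)^{2}$ and commutes with the projection $\Pi$ onto $\mch^{2}$. Let $\bz$ be the column with entries $z$ and $z^{*}$. We let automorphisms act on columns entrywise. For $A\in\mcp$ we have $\|A\bz\|^{2}=2\tau(A^{*}A)$.

The map $u_{y}\mapsto u_{y}\otimes(u_{y}^{*})^{\op}$ extends to a trace preserving embedding $\pi$ of $M$ into $M\bar\otimes M^{\op}$. Set
\[
V_{n}=\left[\begin{matrix}1\otimes(u_{w_{n}}^{*})^{\op}&\ -u_{w_{n}}\otimes1\end{matrix}\right],\qquad B_{n}=\tfrac12\lambda_{n}V_{n}^{*}\pi(a_{n})V_{n}\in\mcp_{0}.
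\]
Then $0\leq B_{n}\leq2$, and both diagonal entries of $B_{n}$ have trace $\frac12\lambda_{n}\tau(a_{n})\geq2\rho$, where $\rho=\lambda^{2}/8$. Since $V_{n}\bz=X_{w_{n}}$ and $a_{n}\cdot X_{w_{n}}$ is skew-adjoint, the entries of $B_{n}\bz$ are $\frac12\lambda_{n}\xi_{n}$ and $\frac12\lambda_{n}\xi_{n}^{*}$. So \eqref{taylor} gives
\begin{equation}\label{contract}
\|\Pi\alpha^{n}_{t}(\bz)-(1-t^{2}B_{n})\bz\|\leq2C_{1}t^{3}.
\end{equation}

The operator $B_{n}$ may have a large kernel, and we deal with this by changing the circular element between steps. For $g,g'\in\Gamma$ and $|\zeta|=1$, the element $\zeta u_{g}zu_{g'}$ is circular and $*$-free from $M$, and together with $M$ it generates $\Mt$. So there is an automorphism $\theta$ of $\Mt$ which fixes $M$ pointwise and has $\theta(\bz)=U\bz$, where
\[
U=\left[\begin{matrix}\zeta\,u_{g}\otimes u_{g'}^{\op}&0\\0&\bar\zeta\,u_{g'}^{*}\otimes(u_{g}^{*})^{\op}\end{matrix}\right].
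\]
These unitaries form a group $\mathcal{U}$. We claim that for each $A\in\mcp$ there is $U\in\mathcal{U}$ such that
\begin{equation}\label{average}
\tau(U^{*}A^{*}AUB_{n})\geq\rho\,\tau(A^{*}A)\qquad\text{for infinitely many }n.
\end{equation}
We may assume $A\neq0$. The element $W$ of least $2$-norm in the closed convex hull of $\{U^{*}A^{*}AU:U\in\mathcal{U}\}$ is positive and commutes with $\mathcal{U}$. Taking $\zeta=i$ and $g=g'=e$ shows that it is diagonal. Its entries are then central in $M\bar\otimes M^{\op}$, so they are scalars, since $\Gamma$ is ICC. Hence $\tau(WB_{n})\geq2\rho\,\tau(A^{*}A)$ for every $n$. As the $B_{n}$ are uniformly bounded, approximating $W$ by one finite convex combination gives a finite subset of $\mathcal{U}$ containing, for each $n$, a unitary that satisfies the inequality in \eqref{average}. This proves the claim.

Fix $0<t\leq1/2$. We construct by induction automorphisms $\psi_{j}$ of $\Mt$ and contractions $A_{j}\in\mcp_{0}$ such that $\|\psi_{j}(x)-x\|_{2}<\epsilon$ for $x\in F$, and
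\begin{equation}\label{induct}
\tau(A_{j}^{*}A_{j})\leq(1-\rho t^{2})^{j},\qquad\|\Pi\psi_{j}(\bz)-A_{j}\bz\|\leq3jC_{1}t^{3}.
\end{equation}
Start with $\psi_{0}=\mathrm{id}$ and $A_{0}=1$. Given $\psi_{j}$ and $A_{j}$, choose $U$ as in \eqref{average} for $A=A_{j}$, with corresponding automorphism $\theta$. Set
\[
\psi_{j+1}=\alpha^{n}_{t}\theta\psi_{j},\qquad A_{j+1}=A_{j}U(1-t^{2}B_{n}),
\]
where $n$ is one of the integers in \eqref{average}, to be taken large. Since $0\leq(1-t^{2}B_{n})^{2}\leq1-t^{2}B_{n}\leq1$, the element $A_{j+1}$ is a contraction and
\[
\tau(A_{j+1}^{*}A_{j+1})\leq\tau\big(U^{*}A_{j}^{*}A_{j}U(1-t^{2}B_{n})\big)\leq(1-\rho t^{2})\,\tau(A_{j}^{*}A_{j}).
\]
For $x\in F$ we have $\|\psi_{j+1}(x)-x\|_{2}\leq\|\psi_{j}(x)-x\|_{2}+\|\alpha^{n}_{t}(x)-x\|_{2}$, which is less than $\epsilon$ for large $n$.

To check the remaining inequality, write $\psi_{j}(\bz)=\mathbf{m}+A_{j}\bz+\mathbf{r}$, with $\mathbf{m}\in M^{2}$ and $\|\mathbf{r}\|\leq3jC_{1}t^{3}$. Then $\theta\psi_{j}(\bz)=\mathbf{m}+A_{j}U\bz+\theta(\mathbf{r})$. The column $\mathbf{m}$ and the matrix $A_{j}U$ involve only finitely many elements of $M$, none depending on $n$, and $\|\alpha^{n}_{t}(z)\|=\|z\|$. So by \eqref{almostid},
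\[
\psi_{j+1}(\bz)=\mathbf{m}+A_{j}U\alpha^{n}_{t}(\bz)+\alpha^{n}_{t}\theta(\mathbf{r})+o(1)
\]
as $n\to\infty$. We apply $\Pi$, and use \eqref{contract} and the fact that $A_{j}U$ is a contraction on $\mch^{2}$. This gives
\[
\|\Pi\psi_{j+1}(\bz)-A_{j+1}\bz\|\leq2C_{1}t^{3}+3jC_{1}t^{3}+o(1),
\]
and taking $n$ large completes the induction.

For $j=\lceil t^{-5/2}\rceil$, the inequalities \eqref{induct} give
\[
\|\Pi\psi_{j}(\bz)\|\leq\sqrt2\,e^{-\rho/(2\sqrt t)}+6C_{1}\sqrt t.
\]
The constants $\rho$ and $C_{1}$ do not depend on $t$, so this is less than $\epsilon$ if $t$ was chosen small enough.
\end{proof}

\begin{theorem}\label{maintheorem}
Let $\Gamma$ be a finitely presented ICC group with $\bet(\Gamma)>0$. Then
\[
L(\Gamma)\cong L(\Gamma)*L(F_{\infty}).
\]
Furthermore, the inclusion of $L(\Gamma)$ into $L(\Gamma)*L(F_{\infty})$ is a pointwise $\|\cdot\|_{2}$-limit of surjective isomorphisms.
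\end{theorem}
\begin{proof}
Write $\widehat M=M*L(F_{\infty})$ as $M*W^{*}(z_{1})*W^{*}(z_{2})*\cdots$, with the $z_{i}$ circular. We first claim that for finite sets $F\subseteq M$ and $F'\subseteq\widehat M$ and for $\epsilon>0$, there is an automorphism $\psi$ of $\widehat M$ with
\begin{equation}\label{aap}
\|\psi(x)-x\|_{2}<\epsilon\quad(x\in F),\qquad\|\psi(y)-E_{M}(\psi(y))\|_{2}<\epsilon\quad(y\in F').
\end{equation}
We may assume $F'$ consists of $*$-polynomials in $z_{1},\dots,z_{r}$ with coefficients in $F$. Since multiplication is $\|\cdot\|_{2}$-Lipschitz on bounded sets, after decreasing $\epsilon$ we may assume $F'=\{z_{1},\dots,z_{r}\}$. Using Proposition \ref{mainprop}, choose successively automorphisms $\psi^{(i)}$ of $M*W^{*}(z_{i})$ such that $\psi^{(i)}(z_{i})$ is within $\epsilon/r$ of an element $m_{i}\in M$, and $\psi^{(i)}$ moves each element of $F\cup\{m_{1},\dots,m_{i-1}\}$ by less than $\epsilon/r$. Extend $\psi^{(i)}$ to $\widehat M$ by fixing the other circular elements. Then $\psi=\psi^{(r)}\cdots\psi^{(1)}$ satisfies \eqref{aap}.

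The passage from \eqref{aap} to an isomorphism is the approximation criterion of \cite{ShFuchs} and \cite[Proposition 1.1]{ShSemi}; we give the short argument. Fix $F$ and $\epsilon$, and $\|\cdot\|_{2}$-dense sequences $(x_{i})$ in $M$ and $(y_{i})$ in $\widehat M$. Let $\gamma_{0}=\mathrm{id}$. At stage $k\geq1$, use \eqref{aap} to choose an automorphism $\psi_{k}$ of $\widehat M$ which moves each element of
\[
F_{k}=F\cup\{x_{1},\dots,x_{k}\}\cup\{m_{i,j}:i\leq j<k\}
\]
by less than $2^{-k}\epsilon$, together with elements $m_{i,k}\in M$ such that $\|\psi_{k}\gamma_{k-1}^{-1}(y_{i})-m_{i,k}\|_{2}<2^{-k}\epsilon$ for $i\leq k$. Put $\gamma_{k}=\gamma_{k-1}\psi_{k}^{-1}$. Then
\[
\|\gamma_{k}(x)-\gamma_{k-1}(x)\|_{2}<2^{-k}\epsilon\quad(x\in F_{k}),\qquad\|y_{i}-\gamma_{k}(m_{i,k})\|_{2}<2^{-k}\epsilon\quad(i\leq k).
\]
So the restrictions $\gamma_{k}|_{M}$ converge pointwise to a trace preserving $*$-homomorphism $\gamma:M\to\widehat M$, which moves each element of $F$ by less than $\epsilon$. We have $\|y_{i}-\gamma(m_{i,k})\|_{2}<2^{1-k}\epsilon$ for all $k\geq i$. Thus the von Neumann subalgebra $\gamma(M)$ is $\|\cdot\|_{2}$-dense in $\widehat M$, and so equals $\widehat M$.
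\end{proof}

Following \cite{DR}, we write $\mathcal{R}_{2}$ for the class of direct sums of a hyperfinite algebra and finitely many interpolated free group factors.

\begin{cor}\label{amalgcor}
Let $\Gamma$ be as in Theorem \ref{maintheorem}, let $B\in\mathcal{R}_{2}$, and let $D$ be a finite dimensional unital subalgebra of both $L(\Gamma)$ and $B$. Then $L(\Gamma)*_{D}B\cong L(\Gamma)$. In particular $L(\Gamma*\Lambda)\cong L(\Gamma)$ for every countable group $\Lambda$ that is free or amenable.
\end{cor}
\begin{proof}
Identify $L(\Gamma)$ with $M*L(F_{\infty})$. Any two trace preserving embeddings of $D$ in a II$_{1}$ factor are unitarily conjugate, so we may assume $D\subseteq L(F_{\infty})$. Then
\[
L(\Gamma)*_{D}B\cong M*(L(F_{\infty})*_{D}B).
\]
The class $\mathcal{R}_{2}$ is closed under amalgamated free products over finite dimensional subalgebras \cite[Theorem 4.5]{DR}, and such a product is a factor when one of its two terms is a II$_{1}$ factor \cite{DyLMS}. Since $L(F_{\infty})*_{D}B$ is not hyperfinite, it is therefore some $L(F_{s})$. Finally
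\[
M*L(F_{s})\cong M*L(F_{\infty})*L(F_{s})\cong M*L(F_{\infty})\cong M.\qedhere
\]
\end{proof}

\begin{cor}\label{soficcor}
For a finitely presented sofic ICC group $\Gamma$ the following are equivalent:
\begin{enumerate}
\item $\bet(\Gamma)>0$,
\item $L(\Gamma)\cong L(\Gamma)*L(F_{\infty})$,
\item $L(\Gamma)$ is a free product of two diffuse tracial von Neumann algebras.
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{maintheorem} shows that (1) implies (2), and (2) clearly implies (3). Since $\Gamma$ is sofic, $L(\Gamma)$ embeds in an ultrapower of the hyperfinite II$_{1}$ factor. A free product of two diffuse algebras with this embedding property is not strongly $1$-bounded (\cite{Jung}, see also \cite{Hayes}). On the other hand, the von Neumann algebra of a finitely presented sofic group with $\bet=0$ is strongly $1$-bounded \cite{ShSofic}. So (3) implies (1).
\end{proof}

In particular, within this class of groups $L(\Gamma)$ remembers whether $\bet(\Gamma)$ vanishes. The corresponding question for all groups is recorded in the introduction of \cite{ShSemi}.

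Remark: The ICC assumption costs little. If $\bet(\Gamma)>0$, the elements with finite conjugacy class form an amenable normal subgroup $\Gamma_{0}$, which is finite by (F4). The group $\Gamma/\Gamma_{0}$ is finitely presented and ICC, with $\bet(\Gamma/\Gamma_{0})=|\Gamma_{0}|\bet(\Gamma)$. So Theorem \ref{maintheorem} applies to the direct summand $L(\Gamma/\Gamma_{0})$ of $L(\Gamma)$, and to $L(\Gamma)$ itself when $\Gamma$ is torsion free. Finite presentation was used in Lemmas \ref{bondlemma} and \ref{tamelemma}, and we do not know whether the theorem holds without it.

\section{Examples}

\begin{eg}
For $\Gamma=F_{n}$, $2\leq n<\infty$, we have $\bet(\Gamma)=n-1$. Theorem \ref{maintheorem} gives $L(F_{n})\cong L(F_{\infty})$, which recovers the theorem of \cite{OAI}.
\end{eg}

\begin{eg}
A group with $n$ generators and $r$ relators has $\bet\geq n-r-1$ (see \cite{Luck}). So Theorem \ref{maintheorem} applies to every torsion free group that has a finite presentation with $r\leq n-2$. This includes every one relator group on three or more generators whose relator is not a proper power.
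\end{eg}

\begin{eg}
Let $\Gamma=\langle x,y\mid x^{p},y^{q},(xy)^{r}\rangle$ with $\frac1p+\frac1q+\frac1r<1$. This cocompact Fuchsian group is ICC and has $\bet(\Gamma)=1-\frac1p-\frac1q-\frac1r$, which can be as small as $\frac1{42}$. Every action of $\Gamma$ on a tree has a fixed point, so $\Gamma$ is neither a nontrivial amalgamated free product nor an HNN extension. Nevertheless $L(\Gamma)\cong L(\Gamma)*L(F_{\infty})$. The conjecture of de la Harpe and Voiculescu, proved in the torsion free case in \cite{ShFuchs}, predicts that $L(\Gamma)$ is a free group factor. We do not prove this, but it would now be enough to show that $L(\Gamma*F_{\infty})$ is one.
\end{eg}

\begin{eg}
Let $\Lambda_{1},\Lambda_{2},\Lambda_{3}$ be infinite, torsion free, finitely presented groups with property (T). Let $\Gamma$ be the quotient of $\Lambda_{1}*\Lambda_{2}*\Lambda_{3}$ by one relator which is not a proper power and satisfies the small cancellation condition $C'(1/8)$ over the free product. Then $\Gamma$ is torsion free and contains each $\Lambda_{i}$ \cite[Chapter V]{LS}. The cocycles of the free product into $\ell^{2}(\Gamma)$ which are coboundaries on each $\Lambda_{i}$ form a module of dimension $3$. The relator removes at most one dimension and the coboundaries of $\Gamma$ account for one more, so $\bet(\Gamma)\geq1$. Thus $L(\Gamma)\cong L(\Gamma)*L(F_{\infty})$. This factor is not a free group factor, since it contains a diffuse subalgebra with property (T) (see \cite{CJ}). So the conclusion of Theorem \ref{maintheorem} cannot in general be strengthened to $L(\Gamma)\cong L(F_{\infty})$.
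\end{eg}

\end{document}
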